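\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\diskbar}{\overline{\mathbb{D}}}
\newcommand{\Sdb}{\mathcal{S}_{d,b}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\title[Newton's Method with Near-Linear Total Cost]{A universal set of starting points from which Newton's method finds all roots in a near-linear number of iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a universal set of starting points from which Newton's method finds all roots in the unit disk of every complex polynomial of degree $d$, with backward error $e^{-b}$. Each orbit runs for $O(b\log^4b)$ steps, whatever the degree. For $b\le d$ the total number of iterations is $db$ up to logarithmic factors, which is optimal up to such factors; earlier universal sets need at least order $d^2$. In particular, $d(\log d)^{O(1)}$ iterations find all roots of polynomials with random coefficients. A version for other compact sets gives the same bound for the centers of the Mandelbrot set of a given period and for periodic points of hyperbolic polynomials.
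\end{abstract}

\maketitle

\section{Introduction}

Newton's method is very fast once it is close to a simple root. The hard part is to get close, and to do so for all roots. We study the cost of this task for the plain iteration $N_p(z)=z-p(z)/p'(z)$, without damping, deflation, or communication between orbits.

Bollob\'as, Lackmann and Schleicher \cite{BLS} name three ingredients of an efficient algorithm based on this iteration: good starting points, a stopping rule, and a complexity bound. For polynomials of degree $d$ with all roots in the unit disk $\disk$, the literature offers the following.
\begin{itemize}
\item A universal set of about $1.11\,d\log^2d$ points meets the basins of all roots \cite{HSS}, and $O(d(\log\log d)^2)$ points do so with high probability \cite{BLS}.
\item The $d$ successful orbits from a similar set need a total of $O(d^4\log^2d+d^3\log^2d\,|\log\eps|)$ iterations for precision $\eps$ \cite{Sch}. For uniformly distributed roots this improves to $O(d^2\log^4d+d\log|\log\eps|)$ \cite{BAS}.
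\end{itemize}
All these sets keep a definite distance from $\disk$. Each orbit then needs order $d$ steps just to reach $\disk$, so the total cannot drop below order $d^2$.

Experiments do much better. Randig, Schleicher and Stoll \cite{RSS} observe near-linear iteration counts for dynamically defined polynomials of degrees up to $2^{30}$, and Mihalache and Vigneron \cite{MV} do so up to degree $2^{40}$. Both methods launch most orbits close to the roots. As pointed out in \cite[Section~2]{RSS}, the known guarantees are lost when the starting points are moved there. Our aim is to prove guarantees for such starting points, with near-linear cost and with the unsuccessful orbits counted as well.

We measure accuracy by backward error. Set $\|p\|:=\max_{\diskbar}|p|$. For a root $\alpha$ and $b>0$, let $Z_b(\alpha)$ be the component containing $\alpha$ of the pseudozero set (compare \cite{Mos})
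\[
\{z\in\C\colon |p(z)|<e^{-b}\|p\|\}\;.
\]
The root $\alpha$ can be moved continuously to any point of $Z_b(\alpha)$ by changing the constant coefficient of $p$ by less than $e^{-b}\|p\|$. So $Z_b(\alpha)$ describes how well $\alpha$ is determined when $p$ is known to about $b$ digits.

\begin{theorem}[Universal Starting Points with Near-Linear Cost]
\label{Thm:Main}
For all $d\ge2$ and $b\ge2$ there are a universal probabilistic set $\Sdb$ of $O((d+b)\log d\,\log^5b)$ points and an integer $T=O(b\log^4b)$ with the following property. For every polynomial $p$ of degree $d$, with probability at least $1-1/d$, there is for each root $\alpha\in\diskbar$ a point $z\in\Sdb$ such that $z$ or $N_p^{\circ T}(z)$ lies in $Z_b(\alpha)$.

A deterministic universal set of $O((d+b)\,b\log^{10}b)$ points achieves the same with certainty.
\end{theorem}

\begin{Remark}
``Universal'' means that the set, or its distribution, depends only on $d$ and $b$. Nothing is assumed about the separation or multiplicity of the roots. Roots outside $\diskbar$ are found by applying the theorem to the reversed polynomial $z^dp(1/z)$. The stopping rule is to stop after $T$ steps and test the residual. For $b\le d$ the total number of iterations is $O(db\log d\,\log^9b)$, and Proposition~\ref{Prop:Lower} shows that the factor $db$ is necessary.

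\medskip
\noindent\emph{Construction of the set $\Sdb$.}
Set $\eta:=\min\{1,b/d\}$ and $\delta_j:=(9/8)^j\eta$. For each $j\ge0$ with $\delta_j\le1+\eta$, take $\lceil60/\delta_j\rceil$ disks of radius $\delta_j$ whose centers are equally spaced on the circle $|z|=1+\eta-\delta_j$. In each disk choose $\lceil Cb\log^5b\,\log d\rceil$ points uniformly and independently, where $C$ is an absolute constant. For the deterministic set, use in each disk a square grid of mesh $\delta_j/(Cb\log^5b)$.
\end{Remark}

The polynomials in the experiments above are small on a fractal set rather than on a disk. Call a compact set $K\subset\C$ of positive capacity \emph{admissible} if its Green function with pole at $\infty$, extended by $0$, satisfies $G_K(z)\le A\dist(z,K)^\gamma$ for some $A,\gamma>0$. Nondegenerate continua are admissible, with $\gamma=1/2$. So are the filled Julia sets of all polynomials of degree at least $2$ \cite[Section~VIII.3]{CG}.

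\begin{theorem}[Other Compact Sets]
\label{Thm:K}
Let $K$ be admissible. Theorem~\ref{Thm:Main} holds for the roots in $K$, with $\|p\|$ replaced by $\max_K|p|$. The sets of starting points depend only on $K$, $d$ and $b$, and their sizes are larger by a factor $O_K(\log d)$.
\end{theorem}

For a simple root with condition number $\kappa=\|p\|/|p'(\alpha)|$, precision $b=O(\log(d\kappa))$ suffices to reach the domain of quadratic convergence. We deduce in Corollary~\ref{Cor:Families} that all roots are found in $d(\log d)^{2+o(1)}$ iterations for random coefficients. For the Mandelbrot and periodic point polynomials of \cite{RSS}, they are found deterministically in $d(\log d)^{3+o(1)}$ iterations.

Both theorems rest on a local result, Theorem~\ref{Thm:Local}, about an arbitrary bounded holomorphic function on a disk. Suppose a zero is determined by $m$ digits. Then, up to powers of $\log m$, a set of starting points of area $1/m$ reaches it in $m$ steps. The classical local theory (see \cite{Sm}) provides only a disk whose area may be exponentially small in $m$.

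\medskip
\noindent\emph{Relation to earlier work.}
Lemma~\ref{Lem:Track} is a form of the channel estimate of \cite{HSS}. The ideas of following orbits with bounded hyperbolic steps and of charging area to each step come from \cite{Sch}. Kim, Martens and Sutherland \cite{KMS} bound the average cost of path lifting, a modified Newton method, by the logarithm of a condition number; like them, we partition a flat surface according to the nearest critical point. Our covering of $\disk$ is essentially that of Moroz \cite{Mor}, who isolates all roots in nearly $d\log\kappa$ bit operations by factoring local approximations of low degree. Near-linear root finding by other algorithms is thus known. What is new here is that independent Newton orbits from a fixed set achieve it. The main new estimate is Proposition~\ref{Prop:Descent}.

\medskip
We write $D(a,r)$ for open disks and $D_r:=D(0,r)$. The constants $c$, $C$ and those in $O(\cdot)$ are absolute, except that they may depend on $K$.

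\section{Immediate Basins and Their Tracks}
\label{Sec:Tracks}

In this section and the next, $m\ge2$ and $q$ is a polynomial of degree at most $n$ with
\begin{equation}
\label{Eq:Standing}
|q|\le1\text{ on }\disk,\quad q(0)=q(4)=0,\quad q'(0)\ne0,\quad \max_{|z|\le1/4}|q|\ge e^{-m}\;.
\end{equation}
The root at $4$ only serves to keep the basin of $0$ from being too large. We write $N:=N_q$ and $F:=q'/q=1/(z-N(z))$.

Let $U$ be the immediate basin of $0$. It is simply connected, and $N\colon U\to U$ is proper of degree between $2$ and $n$; see \cite{Pr,HSS}. Let $\phi\colon U\to\disk$ be a Riemann map with $\phi(0)=0$. Then $\phi\circ N\circ\phi^{-1}(w)=wB(w)$, where $B$ is a Blaschke product of degree less than $n$ with $B(0)=0$.

Let $\rho(z)|dz|$ be the hyperbolic metric of $U$, with curvature $-1$ and distance $d_U$. The map $N$ does not increase $d_U$. For $t=d_U(z,z')$, the Koebe growth and distortion theorems give
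\begin{equation}
\label{Eq:Koebe}
\tfrac12(1-e^{-2t})\le\rho(z)|z-z'|\le\tfrac12(e^{2t}-1),\qquad \rho(z')\le e^{2t}\rho(z)\;.
\end{equation}
Moreover, $\rho(z)\ge1/(2\dist(z,\partial U))$. Hence $\rho\ge1/10$ on $U\cap\disk$, and
\begin{equation}
\label{Eq:Small}
\rho(z)|z-z'|\le\tfrac18\quad\Longrightarrow\quad z'\in U\text{ and }d_U(z,z')\le2\rho(z)|z-z'|\;.
\end{equation}

Define the \emph{depth} $h(z):=d_U(0,z)$ and set $h_1:=\min\{h,1\}$. Since $|wB(w)|\le|w|^2$, we have
\begin{equation}
\label{Eq:Depth}
h(N(z))\le\log\cosh h(z)\le\min\left\{\tfrac12h(z)^2,\ h(z)-\tfrac12h_1(z)\right\}\;.
\end{equation}
In particular $d_U(z,N(z))\ge h_1(z)/2$, so \eqref{Eq:Koebe} yields
\begin{equation}
\label{Eq:Step}
\rho(z)|z-N(z)|\ge\frac{h_1(z)}4,\qquad \min\{\rho(z),\rho(0)\}\,|z|\ge\frac{h_1(z)}4\;.
\end{equation}
Thus $|F|\le4\rho$ wherever $h\ge1$.

\begin{lemma}
\label{Lem:Lipschitz}
The function $\log|q(z)/z|$ is $120$-Lipschitz with respect to $d_U$. If $z\in U$ and $\sigma=d_U(z,N(z))$, then $|q'(z)|\ge\frac18e^{-2\sigma}|q(z)/z|$.
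\end{lemma}
\begin{proof}
The Euclidean gradient of $\log|q(z)/z|$ has norm $|F-1/z|$. Where $h\ge1$, this is at most $8\rho$ by \eqref{Eq:Step}. Where $0<h\le1$, \eqref{Eq:Koebe} and \eqref{Eq:Depth} give $|N(z)|\le h^2/\rho(0)\le e^2h^2/\rho(z)$. Then \eqref{Eq:Step} gives
\[
\left|F-\frac1z\right|=\frac{|N(z)|}{|z|\,|z-N(z)|}\le16e^2\rho(z)<120\rho(z)\;.
\]
For the second claim, note that $\sigma\le2h$. Therefore
\[
\rho(z)|z-N(z)|\le e^{2\sigma}\min\{\sigma,\tfrac12\}\le2e^{2\sigma}h_1\le8e^{2\sigma}\rho(z)|z|\;,
\]
and $|q'|=|q|/|z-N(z)|$.
\end{proof}

A \emph{$\tau$-track} is a piecewise smooth curve $\Gamma\colon[0,\infty)\to U$ with $\Gamma(s+1)=N(\Gamma(s))$ whose restriction to $[0,1]$ has hyperbolic length at most $\tau$. Its restriction to any $[s,s+1]$ then has length at most $\tau$, and $\Gamma(s)\to0$ as $s\to\infty$. Every curve in $U$ from a point to its image generates a track.

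\begin{lemma}
\label{Lem:Track}
There is a $\log(6n)$-track in $\overline{D}_{1/2}$ that starts on $\partial D_{1/2}$.
\end{lemma}
\begin{proof}
Let $\xi_i$ be the solutions of $B=1$; there are fewer than $n$. The Herglotz representation of $(1+B)/(1-B)$ reads
\[
\frac{1-|B(w)|^2}{|1-B(w)|^2}=\sum_ic_i\frac{1-|w|^2}{|\xi_i-w|^2},\qquad c_i>0,\quad\sum_ic_i=1\;.
\]
Choose $i$ with $c_i\ge1/n$. For $w=r\xi_i$ with $0<r<1$, the right side is at least $1/(n(1-r^2))$. With $z=\phi^{-1}(w)$ and $t=d_U(z,N(z))$, we obtain
\[
\sinh^2\frac t2=\frac{|w|^2|1-B(w)|^2}{(1-|w|^2)(1-|wB(w)|^2)}\le n\;,
\]
so $t\le\log(6n)$.

These points $z$ are unbounded as $r\to1$. Otherwise they would accumulate at a finite point of $\partial U$, which by \eqref{Eq:Koebe} would be fixed by $N$; but all finite fixed points are attracting. Choose such a $z$ with $|z|>1/2$, and take the track generated by the geodesic from $z$ to $N(z)$. Discard the part before its last visit to $\partial D_{1/2}$.
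\end{proof}

\section{Descending Along a Track}

Newton's method need not decrease $|q|$. We show that along a track it does so at a definite rate, apart from a bounded total loss.

We use the \emph{flat metric} $|F|\,|dz|$ on the complement of the roots. It is complete, and it is Euclidean in the local coordinate $\log q$ away from the zeros of $F$. These zeros are the finite poles of $N$, and we call them \emph{poles}. A pole of order $\nu$ is a cone point with angle $2\pi(\nu+1)$. The function $\log|q|$ is $1$-Lipschitz in this metric.

\begin{lemma}
\label{Lem:Regular}
There is an absolute constant $R$ with the following property. Let $q$ be any polynomial with at least two distinct roots, and let $z$ be a point with $q(z)\neq0$ and flat distance at least $R$ from all poles. Then either
\[
|q(N(z))|\le e^{-1/2}|q(z)|\quad\text{and}\quad|N'(z)|\ge1/3\;,
\]
or $z$ lies in the immediate basin of a root, at hyperbolic distance less than $1$ from that root.
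\end{lemma}
\begin{proof}
Suppose $(q_j,z_j)$ are counterexamples for distances $R_j\to\infty$. Normalize so that $z_j=0$ and $q_j(0)=q_j'(0)=1$. The Newton maps then satisfy $N_j(0)=-1$.

By path lifting there is a holomorphic map $\psi_j$ on $D_{R_j}$ with $\psi_j(0)=0$ and $q_j(\psi_j(w))=e^w$. It satisfies $\psi_j'(0)=1$ and $N_j\circ\psi_j=\psi_j-\psi_j'$. If $\psi_j(w)=\psi_j(w')$, then $w-w'\in2\pi i\Z$. Hence $\psi_j$ is univalent on every disk of radius $\pi$ in its domain, and Bieberbach's inequality gives $|\psi_j''/\psi_j'|\le4/\pi$ on $D_{R_j-\pi}$.

By the theorems of Montel and Liouville, a subsequence of $\psi_j''/\psi_j'$ converges locally uniformly to a constant $a$. So $\psi_j$ converges to $\psi(w)=(e^{aw}-1)/a$, read as $w$ if $a=0$. If $a\ne0$, then by Hurwitz' theorem $\psi_j$ has zeros converging to $2\pi i/a$. These lie in $2\pi i\Z$, so $1/a\in\Z$.

Suppose first that $a\ne1$, so that $a\in[-1,1/2]$. Then $N_j'(0)\to1-a\ge1/2$. Moreover $\psi(w^*)=-1$ for $w^*=\log(1-a)/a\le-\log2$, where $w^*=-1$ if $a=0$. By Hurwitz' theorem, $\psi_j(w_j)=-1$ for some $w_j\to w^*$. Thus $|q_j(N_j(0))|\to e^{w^*}\le1/2$, and the first alternative holds for large $j$.

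Now suppose that $a=1$. For large $j$ we have $\psi_j(2\pi i)=0$, and so $\psi_j(w+2\pi i)=\psi_j(w)$ by uniqueness of local inverses. Thus $\psi_j$ maps $[\log10,\log10+2\pi i]$ to a closed curve, and these curves converge to the circle $|z+1|=10$. On them, $q_j(z)-(1+z)=e^w-1-\psi_j(w)\to0$. By the maximum principle, $q_j\to1+z$ on $D(-1,9)$, and so $N_j\to-1$ on $D(-1,8)$. Hence $q_j$ has a root $\alpha_j\to-1$ whose immediate basin contains $D(\alpha_j,4)$. The second alternative holds for large $j$, a contradiction.
\end{proof}

We return to the polynomial $q$ from \eqref{Eq:Standing}. Both $q$ and $q'$ are bounded by $16$ on $D_{15/16}$, and each has modulus at least $e^{-m}$ somewhere in $\overline D_{1/4}$. By the Poisson--Jensen formula, each has $O(m)$ zeros in $D_{7/8}$, and its logarithmic derivative has $L^1$ norm $O(m)$ there. Since $F'/F=q''/q'-q'/q$, we get
\begin{equation}
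\label{Eq:L1}
\int_{D_{7/8}}\big(|F|+|F'/F|\big)\,dx\,dy=O(m)\;.
\end{equation}

\begin{lemma}
\label{Lem:Area}
The points of $D_{3/4}$ within flat distance $R+1$ of a pole form a set of flat area $O(m)$.
\end{lemma}
\begin{proof}
By \eqref{Eq:L1}, there is a circle $X$ about $0$, with radius in $(3/4,7/8)$ and avoiding the zeros of $qq'$, such that $\int_X(|F|+|F'/F|)\,|dz|=O(m)$. So $X$ has flat length $O(m)$. Its total absolute flat curvature is at most $2\pi+\int_X|F'/F|\,|dz|=O(m)$.

Let $E$ be the union of $X$ and the poles inside $X$. Every point in question has flat distance at most $R+1$ from $E$. A shortest path to $E$ meets no pole before its end, so it is a straight segment. It ends at a pole or perpendicularly on $X$.

The segments from a pole of order $\nu$ cover flat area at most $\pi(\nu+1)(R+1)^2$, and the orders add up to $O(m)$. The normal segments from $X$ cover flat area at most $R+1$ times its length plus $(R+1)^2/2$ times its total absolute curvature.
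\end{proof}

\begin{proposition}[Descent]
\label{Prop:Descent}
If $\tau\ge2$ and $\Gamma$ is a $\tau$-track in $\overline D_{2/3}$, then
\[
\log|q(\Gamma(s))|\le Cm\tau^4-s/5\qquad\text{for all }s\ge0\;.
\]
\end{proposition}
\begin{proof}
Set $z_j:=\Gamma(j)$ and $\Gamma_j:=\Gamma|_{[j,j+1]}$. Let $\ell_j$ be the Euclidean length of $\Gamma_j$ and $\lambda_j$ its flat length. We have $\ell_j\le10\tau$. Let $J\ge0$ be the first index with $h(z_J)\le\tau+2$.

Suppose first that $J\ge1$. For $j<J$ we have $h>2$ on $\Gamma_j$, and hence $\lambda_j\le4\tau$. For $0\le j\le J$ define
\[
\Psi_j:=\log|q(z_j)|-\tfrac14\log\ell_j\;.
\]
We divide the steps $j<J$ into three types.

\emph{Regular steps:} all of $\Gamma_j$ has flat distance at least $R$ from the poles. Since $h>2$, the first alternative of Lemma~\ref{Lem:Regular} holds along $\Gamma_j$. So $\ell_{j+1}\ge\ell_j/3$, and
\[
\Psi_{j+1}-\Psi_j\le-\tfrac12+\tfrac14\log3<-\tfrac15\;.
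\]

\emph{Short steps:} $\lambda_j\le1/10$. For $z$ on $\Gamma_j$ we have $|z-N(z)|\le\ell_j+\ell_{j+1}$, so $\lambda_j\ge\ell_j/(\ell_j+\ell_{j+1})$. Hence $\ell_{j+1}\ge9\ell_j$, and
\[
\Psi_{j+1}-\Psi_j\le\tfrac1{10}-\tfrac14\log9<-\tfrac15\;.
\]

\emph{Bad steps:} all others. By \eqref{Eq:Koebe} and \eqref{Eq:Step}, we have $\ell_j\le\tau e^{2\tau}/\rho(z_{j+1})$ and $\ell_{j+1}\ge1/(4\rho(z_{j+1}))$. So
\[
\Psi_{j+1}-\Psi_j\le4\tau+\tfrac14\log(4\tau e^{2\tau})\le5\tau\;.
\]

We now count the bad steps. If $j$ is bad, then $\Gamma_j$ has a subarc of flat length $1/10$ that comes within flat distance $R$ of a pole. This subarc has hyperbolic length at most $\tau$, so it contains a point $\zeta_j$ with $|F(\zeta_j)|\ge\rho(\zeta_j)/(10\tau)$. Consider
\[
\Delta_j:=D\big(\zeta_j,\,1/(200\rho(\zeta_j))\big)\subset D_{3/4}\;.
\]
By \eqref{Eq:Small}, this disk lies within hyperbolic distance $1/100$ of $\zeta_j$. Since $|F|\le4\rho$ there, it lies within flat distance $R+1$ of a pole. By the mean value inequality for $|F|^2$, its flat area is at least $c/\tau^2$.

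If $\Delta_i$ meets $\Delta_j$, then $d_U(z_i,z_j)\le2\tau+1$. The depth drops by at least $1/2$ in each step before $J$, so $|i-j|\le4\tau+2$. Hence no point lies in more than $O(\tau)$ of these disks. By Lemma~\ref{Lem:Area}, there are $O(m\tau^3)$ bad steps.

Therefore $\Psi_j\le\Psi_0+O(m\tau^4)-j/5$ for $j\le J$. From $\ell_0\ge|q(z_0)/q'(z_0)|$ we get $\Psi_0\le\frac34\log|q(z_0)|+\frac14\log|q'(z_0)|\le1$. Together with $\ell_j\le10\tau$ and $\lambda_j\le4\tau$, this proves the claim for $s\le J$.

Finally, let $J\ge0$ be arbitrary, $s\ge J$, and $y:=\Gamma(s)$. We have $h\le2\tau+2$ on $\Gamma_J$. So \eqref{Eq:Depth} gives $h(y)\le2\tau+2$ and $h(y)\le e^{O(\tau)}2^{J-s}$, and then \eqref{Eq:Koebe} gives
\[
\rho(0)|y|\le e^{O(\tau)}2^{J-s}\;.
\]
If $J=0$, the claim follows from $|q(y)|\le|y|$ and $\rho(0)\ge1/10$. If $J\ge1$, then $\rho(0)|z_J|\ge1/4$ by \eqref{Eq:Step}, and $d_U(y,z_J)\le3\tau+4$. Lemma~\ref{Lem:Lipschitz} then gives $|q(y)|\le e^{O(\tau)}2^{J-s}|q(z_J)|$, and the claim follows from the case $s=J$.
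\end{proof}

\section{Hitting One Root}

A fast track must be wide on average, because otherwise it could not cross the disk in so few steps. This gives a large set of good starting points. An approximation argument then removes the dependence on the degree.

\begin{theorem}[Local Area and Time Bound]
\label{Thm:Local}
For every $m\ge2$ there is an integer $T=O(m\log^4m)$ with the following property. Let $g$ be holomorphic on $\disk$ with $|g|\le1$, $g(0)=0$ and $\max_{|z|\le1/8}|g|\ge e^{-m}$. Then there is an open set $G\subset D_{1/3}$ such that
\begin{itemize}
\item $G$ has area at least $c/(m\log^5m)$ and contains a disk of radius $c/(m\log^5m)$;
\item for $z\in G$, the first $T$ Newton iterates stay in $D_{1/3}$, and $N_g^{\circ T}(z)$ lies in the component of $\{|g|<e^{-m}\}$ that contains $0$.
\end{itemize}
\end{theorem}
\begin{proof}
Set $\tilde g(z):=g(z/2)/2=\sum_{j\ge1}a_jz^j$, so that $|a_j|\le2^{-j-1}$. Let
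\[
n:=\lceil C_0m\log^5m\rceil,\qquad\tau:=1+\log(6n)\;,
\]
where $C_0$ is a large constant, chosen last; in particular $n\ge2m+4$. Until it is chosen, no other constant depends on $C_0$.

Truncate the series after the term of degree $n-1$. If $a_1=0$, add $2^{-n-1}z$. Then add the multiple of $z^n$ that makes the result vanish at $4$; its coefficient has modulus at most $2^{-n-1}$. The resulting polynomial $q$ satisfies \eqref{Eq:Standing} with $m+2$ in place of $m$, and
\begin{equation}
\label{Eq:Approx}
|q-\tilde g|\le2^{1-n},\qquad|q'-\tilde g'|\le2^{3-n}\qquad\text{on }D_{2/3}\;.
\end{equation}
By Proposition~\ref{Prop:Descent}, there is $T=\lceil C_1m\tau^4\rceil$ such that $|q|\le e^{-m}/8$ after time $T$ on every $\tau$-track in $\overline D_{2/3}$.

Let $\Gamma$ be the track from Lemma~\ref{Lem:Track}. Since $\rho\ge1/10$ in $\disk$, all points within hyperbolic distance $1/100$ of $\Gamma$ lie in $D_{2/3}$.

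\emph{The starting points.}
By \eqref{Eq:L1}, some circle $|z|=r$ with $1/4<r<1/3$ has flat length $O(m)$. The maximum of $|q|$ on it is at least $e^{-m-2}$, so $|q|\ge e^{-O(m)}$ on the whole circle. The track $\Gamma$ meets this circle at some time $s_1$, and $s_1=O(m\tau^4)$ by Proposition~\ref{Prop:Descent}. Thus the arc $\Gamma([0,s_1])$ has hyperbolic length $O(m\tau^5)$ and Euclidean diameter at least $1/6$.

Choose a maximal set of points $y_1,\dots,y_k$ on this arc with mutual hyperbolic distances at least $1/200$. Then $k=O(m\tau^5)$. The hyperbolic balls of radius $1/200$ about the $y_i$ cover the arc, and they have Euclidean diameters $O(1/\rho(y_i))$. Hence
\begin{equation}
\label{Eq:Widths}
\sum_{i=1}^k1/\rho(y_i)\ge c\;.
\end{equation}
Let $G'$ be the union of the disks $D(y_i,1/(1000\rho(y_i)))$. By \eqref{Eq:Small}, each lies within hyperbolic distance $1/500$ of its center, so they are disjoint. By \eqref{Eq:Widths}, one of them has radius at least $c/k$. By the Cauchy--Schwarz inequality, $G'$ has area at least $c/k$.

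\emph{Their orbits under $N=N_q$.}
Let $x\in G'$, and let $\beta$ be a geodesic of length at most $1/500$ from $x$ to a point $\Gamma(s)$ with $s\le s_1$. Follow $\beta$, then $\Gamma|_{[s,s+1]}$, then $N(\beta)$ backwards. This curve from $x$ to $N(x)$ generates a $\tau$-track within distance $1/500$ of $\Gamma$. Therefore $N^{\circ T}(x)$ is joined to $0$ by a curve in $D_{2/3}$ on which $|q|\le e^{-m}/8$.

\emph{Their orbits under $N_{\tilde g}$.}
Let $V$ be the closed hyperbolic $1/100$-neighborhood of $\Gamma([0,s_1+T])$. It has hyperbolic diameter $O(m\tau^5)$, and $d_U(z,N(z))\le\tau$ on $V$. It contains the point $\Gamma(s_1)$, where $|q(z)/z|\ge e^{-O(m)}$. By \eqref{Eq:Widths}, it also contains a point where $\rho=O(k)$. So \eqref{Eq:Koebe} and Lemma~\ref{Lem:Lipschitz} give
\[
\rho\le M\quad\text{and}\quad|q'|\ge1/M\quad\text{on }V,\qquad\text{where }M=e^{O(m\tau^5)}\ge1\;.
\]
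We have $\tau=O(\log C_0\cdot\log m)$. We can therefore fix $C_0$ so large that
\[
\eps:=8M^32^{3-n}\le e^{-m}/(200\,T)\qquad\text{for all }m\ge2\;.
\]
Then \eqref{Eq:Approx} gives $|N_{\tilde g}-N|\le4M^22^{3-n}$ on $V$, and \eqref{Eq:Small} gives $d_U(N_{\tilde g}(z),N(z))\le\eps$ there. Since $N$ does not increase $d_U$, induction on $j\le T$ shows that
\[
N_{\tilde g}^{\circ j}(x)\in V\qquad\text{and}\qquad d_U\big(N_{\tilde g}^{\circ j}(x),N^{\circ j}(x)\big)\le j\eps\;.
\]

The two $T$-th iterates thus have Euclidean distance at most $e^{-m}/20$, and $|q'|\le3$ on the segment between them. So $N_{\tilde g}^{\circ T}(x)$ is joined to $0$ by a curve in $D_{2/3}$ on which
\[
|\tilde g|\le(\tfrac18+\tfrac3{20})e^{-m}+2^{1-n}<e^{-m}/2\;.
\]
As $\tau=O(\log m)$, the set $G:=G'/2$ has all the required properties.
\end{proof}

\begin{Remark}
The last part of the proof also absorbs rounding errors. The theorem remains true if, in every step, $g$, $g'$ and the new iterate are computed with absolute errors of at most $2^{-Cm\log^5m}$.
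\end{Remark}

\section{Hitting All Roots}

It remains to cover $K$ by few disks on which no polynomial of degree $d$ can grow much. Let $\eta:=\min\{1,b/d\}$, and write $\|p\|$ for the maximum of $|p|$ on $K$. For $K=\diskbar$, set $\delta(a):=1+\eta-|a|$. For other admissible $K$, let $\delta(a)$ be the distance from $a$ to $\{G_K\ge\eta\}$. In both cases $\delta$ is $1$-Lipschitz. The Bernstein--Walsh inequality $|p|\le e^{dG_K}\|p\|$ \cite[Section~5.5]{Ra} gives
\begin{equation}
\label{Eq:BW}
|p|\le e^b\|p\|\quad\text{on }D(a,\delta(a)),\quad\text{for all }a\in K\;.
\end{equation}

\begin{lemma}
\label{Lem:Net}
There are points $a_1,\dots,a_k\in K$ such that every $a\in K$ satisfies $|a-a_i|\le\delta(a_i)/4$ for some $i$. Here $k=O(1/\eta)$ for $K=\diskbar$, and $k=O((\log d)/\eta)$ in general.
\end{lemma}
\begin{proof}
For $K=\diskbar$, take the centers described in the introduction. There are $\sum_j\lceil60/\delta_j\rceil=O(1/\eta)$ of them. If $\delta_j\le\delta(a)<\delta_{j+1}$, then $a$ is within $\delta_j/8+\delta_j/16$ of a center on the $j$-th circle.

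In general, set $t_0:=(\eta/6A)^{1/\gamma}$. Then $t_0\le\delta\le C$ on $K$. Take a maximal family of points $a_i\in K$ for which the disks $D(a_i,\delta(a_i)/10)$ are disjoint. Every $a\in K$ satisfies $|a-a_i|\le(\delta(a)+\delta(a_i))/10$ for some $i$, and hence $|a-a_i|\le2\delta(a_i)/9$.

To count these points, let $\mu$ be the equilibrium measure of $K$. By Jensen's formula, the mean of $G_K$ on the circle of radius $u$ about $a_i$ is
\[
I_i(u)=\int_0^u\mu\big(\overline D(a_i,t)\big)\,\frac{dt}t\;.
\]
Admissibility gives $I_i(t_0)\le\eta/6$. The function $G_K\ge0$ is subharmonic and takes the value $\eta$ at distance $\delta(a_i)$ from $a_i$. So the Poisson integral gives $I_i(2\delta(a_i))\ge\eta/3$, and therefore
\[
\frac{k\eta}6\le\sum_i\int_{t_0}^{2\delta(a_i)}\mu\big(\overline D(a_i,t)\big)\,\frac{dt}t\;.
\]
For fixed $w$ and $t$, at most $21^2$ indices satisfy $|a_i-w|\le t\le2\delta(a_i)$, because the corresponding disks $D(a_i,t/20)$ are disjoint. Hence the right side is at most $21^2\log(2C/t_0)=O(\log d)$.
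\end{proof}

For simple roots, a small backward error means that quadratic convergence has begun. The following estimate is standard.

\begin{lemma}
\label{Lem:Quadratic}
Let $g$ be holomorphic on $\disk$ with $|g|\le1$, $g(0)=0$ and $\theta:=|g'(0)|>0$. If $|z|\le\theta/16$, then $|N_g^{\circ j}(z)|\le2^{-2^j}$ for all $j\ge0$. Moreover, $|g|\ge3\theta^2/64$ on the circle $|z|=\theta/16$.
\end{lemma}
\begin{proof}
We have $\theta\le1$, and $|g''|\le8$ on $D_{1/2}$. For $|z|\le\theta/16$ this gives $|g'(z)|\ge\theta/2$ and $|zg'(z)-g(z)|\le4|z|^2$. Hence $8|N_g(z)|/\theta\le(8|z|/\theta)^2$. Also $|g(z)|\ge\theta|z|-4|z|^2$.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorems~\ref{Thm:Main} and~\ref{Thm:K}]
Let $T$ be as in Theorem~\ref{Thm:Local} for $m=2b$, and set $L:=b\log^5b$. Take the points $a_i$ from Lemma~\ref{Lem:Net}. In each disk $D(a_i,\delta(a_i))$, place $\lceil CL\log d\rceil$ uniform independent points, or else a square grid of mesh $\delta(a_i)/(CL)$. Since $1/\eta\le(d+b)/b$, these sets have the stated sizes.

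Let $\alpha\in K$ be a root, and choose $i$ with $|\alpha-a_i|\le\delta(a_i)/4$. Then $3/4\le\delta(\alpha)/\delta(a_i)\le5/4$, so $D(\alpha,\delta(\alpha)/3)\subset D(a_i,\delta(a_i))$. By \eqref{Eq:BW}, the function
\[
g(\zeta):=\frac{p(\alpha+\delta(\alpha)\zeta)}{e^b\|p\|}
\]
is bounded by $1$ on $\disk$. Its Newton map is affinely conjugate to $N_p$, and the set $\{|g|<e^{-m}\}$ corresponds to $\{|p|<e^{-b}\|p\|\}$.

If $|g|<e^{-m}$ on $\overline D_{1/8}$, then $D(\alpha,\delta(\alpha)/8)\subset Z_b(\alpha)$. Otherwise Theorem~\ref{Thm:Local} applies. In either case, consider the points $z\in D(a_i,\delta(a_i))$ for which $z$ or $N_p^{\circ T}(z)$ lies in $Z_b(\alpha)$. They fill a fraction at least $c/L$ of this disk, and they include a disk of radius $c\,\delta(a_i)/L$.

For large $C$, the grid therefore contains such a point. The random points all miss with probability at most $e^{-cC\log d}\le d^{-2}$. A union bound over at most $d$ roots finishes the proof.
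\end{proof}

\begin{corollary}[Simple Roots]
\label{Cor:Simple}
Let $\kappa\ge1$ and $b\ge2\log\kappa+C\log d$. If $\alpha\in K$ is a root with $\|p\|/|p'(\alpha)|\le\kappa$, then the starting point $z$ provided by Theorem~\ref{Thm:Main} or~\ref{Thm:K} satisfies
\[
|N_p^{\circ(T+j)}(z)-\alpha|\le2^{-2^j}\qquad\text{for all }j\ge0\;.
\]
\end{corollary}
\begin{proof}
By admissibility and the Bernstein--Walsh inequality, $|p|\le e\|p\|$ on a disk $D(\alpha,r)$ with $d^{-O(1)}\le r\le1$. Apply Lemma~\ref{Lem:Quadratic} to $p(\alpha+r\zeta)/(e\|p\|)$, for which $\theta\ge r/(e\kappa)$. For large $C$ we have $e^{-b-1}\le3\theta^2/64$. So $Z_b(\alpha)$ lies in $D(\alpha,r\theta/16)$, where the convergence is quadratic.
\end{proof}

In the next statement, every iteration of every orbit is counted. In the first two cases, roots outside $\diskbar$ are found as reciprocals of roots of the reversed polynomial, and the precision refers to these reciprocals.

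\begin{corollary}[Near-Linear Complexity]
\label{Cor:Families}
For $d\ge3$, Newton's method finds all $d$ roots with precision $2^{-d}$ within the following total numbers of iterations.
\begin{enumerate}
\item Let $p$ be any polynomial of degree $d$ with $\|p\|=1$, and let $2^{-d}\le\eps\le1/2$. Choose $v_0,v_1$ uniformly and independently in $D_\eps$. For the polynomial $p+v_0+v_1z^d$,
\[
O\big(d\log d\,\log(d/\eps)\,(\log\log(d/\eps))^9\big)
\]
iterations suffice with probability $1-O(1/d)$.
\item For independent standard complex Gaussian coefficients, with probability $1-O(1/d)$, it suffices to use $O(d\log^2d\,(\log\log d)^9)$ iterations.
\item Let $f_c(z)=z^2+c$. For the Mandelbrot polynomial $p_n(c)=f_c^{\circ n}(0)$, of degree $d=2^{n-1}$, a deterministic set needs $O(d\log^3d\,(\log\log d)^{14})$ iterations.
\item The bound in {\rm(3)} also holds for $f^{\circ n}(z)-z$, where $f$ is a fixed hyperbolic or postcritically finite polynomial of degree at least $2$.
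\end{enumerate}
\end{corollary}
\begin{proof}
By Corollary~\ref{Cor:Simple}, it is enough to show that all condition numbers are $O(d/\eps)$ in case (1), and $d^{O(1)}$ in the other cases. The last $\lceil\log_2d\rceil$ steps of each orbit do not affect the bounds.

(1) Let $\tilde p:=p+v_0+v_1z^d$, so that $\|\tilde p\|\le2$. Fix $v_1$; then $\tilde p'$ does not depend on $v_0$. If $\tilde p$ has a root in $\diskbar$ with $|\tilde p'|<\theta$, then $-v_0$ lies in the image of $\diskbar\cap\{|\tilde p'|<\theta\}$ under $p+v_1z^d$. This image has area at most $\pi\theta^2$. For $\theta=\eps/d$, the event thus has probability at most $d^{-2}$. The same argument applies to the reversed polynomial, with $v_0$ and $v_1$ exchanged.

(2) Use the same argument with $\theta=1/d$, since the coefficients have density at most $1/\pi$. By Markov's inequality, $\|p\|\le d^2$ with probability $1-O(1/d)$.

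(3) Let $K$ be the Mandelbrot set. It is connected \cite{DH}, it contains all roots of $p_n$, and $|p_n|\le2$ on it. A root $c_0$ is the center of a hyperbolic component $W\subset D_2$ of some period $k$ dividing $n$. For $c\in W$, let $z(c)$ be the attracting periodic point with $z(c_0)=0$. Differentiating $f_c^{\circ n}(z(c))=z(c)$ at $c_0$ gives $z'(c_0)=p_n'(c_0)$. The multiplier
\[
\lambda(c)=\prod_{i=0}^{k-1}2f_c^{\circ i}(z(c))
\]
therefore satisfies $|\lambda'(c_0)|\le2\cdot4^{k-1}|p_n'(c_0)|$. On the other hand, $\lambda\colon W\to\disk$ is a conformal isomorphism \cite{DH}. Cauchy's estimate for its inverse gives $|\lambda'(c_0)|\ge1/2$. Hence $|p_n'(c_0)|\ge4^{-n}$, and the condition number is at most $8d^2$.

(4) Let $K$ be the filled Julia set. It contains all roots, and $|f^{\circ n}(z)-z|$ is bounded on $K$ by the diameter of $K$. The map $f$ has finitely many attracting cycles, and it is expanding on its Julia set in a smooth or an orbifold metric \cite[Chapter~V]{CG}. So the moduli of the multipliers of its cycles are bounded away from $1$. Hence $|(f^{\circ n})'(\alpha)-1|$ is bounded below, uniformly in $n$ and in the root $\alpha$.
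\end{proof}

Finally, we show that the total cost in Theorem~\ref{Thm:Main} is optimal up to logarithmic factors.

\begin{proposition}[Lower Bound]
\label{Prop:Lower}
Let $10\le b\le d$, and consider a universal probabilistic set of at most $\nu$ points. Suppose that for every polynomial of degree $d$ with all roots in $\disk$, with probability at least $1/2$, each $Z_b(\alpha)$ is reached from this set within $T$ steps. Then $\nu\,(T+\log d)\ge c\,db$.
\end{proposition}
\begin{proof}
Consider $p(z)=z^d-e^{-s}$ for $0<s\le b/2$. Set $u:=e^sz^d$ and $x:=\log|u|$. On $Z_b(\alpha)$ we have $|u-1|<2e^{-5}<3/128$, and in particular $|x|<1$. Apply Lemma~\ref{Lem:Quadratic} to $((1+\zeta/d)^d-1)/2$, where $z=\alpha(1+\zeta/d)$. It shows that $Z_b(\alpha)$ lies in the basin of $\alpha$. So each root needs its own starting point, and $\nu\ge d$. We may therefore assume that $T\le d/2$.

We have $N_p(z)=z(1-1/d+1/(du))$. If $x\ge0$, one step decreases $x$ by at most $3$. If $x\le-4\log d$, the next value is at least
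\[
x+d(|x|-\log2d)\ge3d>3T+1\;.
\]
So a successful starting point must satisfy $-4\log d\le x\le3T+1$.

Now choose $s$ uniformly in $(0,b/2]$. Any given point satisfies this condition with probability $O((T+\log d)/b)$. The expected number of successful points is at least $d/2$, and the claim follows.
\end{proof}

\begin{Remark}
Theorem~\ref{Thm:Main} controls the backward error, and it does not report how many roots a set $Z_b(\alpha)$ contains. A small forward error can require large $b$. For instance, if a definite fraction of the roots lie in $D_{1/2}$, as in the random model of \cite{BAS}, then the condition number is exponential in $d$ \cite{Mor}. For such polynomials we do not get below $d^2$ iterations.

On the other hand, the bound never has to be much worse than quadratic. For a monic polynomial with roots in $\disk$ and $b=d\log(8/\eps)$, each $Z_b(\alpha)$ has capacity at most $\eps/4$, and hence diameter at most $\eps$.
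\end{Remark}

\begin{Remark}
We have not optimized the exponents of $\log b$; they come from the count of bad steps in Proposition~\ref{Prop:Descent}. Nor have we computed the absolute constants, one of which arises from the compactness argument in Lemma~\ref{Lem:Regular}. Our bounds count Newton iterations; for general $K$ they do not include the cost of locating the points $a_i$. It is natural to ask whether Theorem~\ref{Thm:Local} holds with time $O(m)$ and area $c/m$.
\end{Remark}

\end{document}
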